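\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{note}[thm]{Note}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\e}{\mathbf{e}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\title{Paths of Einstein metrics and obstructions to desingularization}
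\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that a compact Einstein orbifold of dimension $n\ge4$, with $\Ric=\Lambda g$, is a limit of smooth Einstein manifolds whose curvature is bounded in $L^{n/2}$. This bound is automatic when $n=4$. We prove that the Weyl curvature satisfies $|W|\ge c|\Lambda|$ at every singular point, where $c>0$ depends only on $n$ and on the order of the local group. Nothing is assumed about the trees of singularities that form. In particular, singular spherical and hyperbolic orbifolds are not such limits in any dimension. We also prove that the normalized Einstein constant is eventually constant along such a degeneration. Thus the volumes of closed Einstein $4$-manifolds with $\Ric=3g$ can accumulate only at $0$. The proofs replace a degenerating sequence by a path of Einstein metrics, using a path selection theorem of OpenAI.
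\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Solutions of the Einstein equation
\[ \Ric(g)=\Lambda g \]
in dimension $n\ge4$ can degenerate without collapsing. If $\int|\Rm|^{n/2}$ stays bounded, the limit is an Einstein orbifold, and a finite tree of Ricci-flat ALE orbifolds appears at each of its singular points \cite{and,bkn,ban}. Anderson asked which orbifolds arise in this way \cite{andsurv}.

Our orbifolds always have isolated singularities. A \emph{desingularization} of a compact Einstein $n$-orbifold $(M_o,\g_o)$ is a sequence of closed smooth Einstein $n$-manifolds $(M_i,g_i)$ which converges to it in the Gromov-Hausdorff sense, and for which the Einstein constants $\Lambda_i$ and the integrals $\int|\Rm|^{n/2}$ are bounded. Such a sequence is noncollapsed. When $n=4$, the integral bound follows from the other conditions \cite{cn}.

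\subsection*{Known obstructions}
Biquard found an obstruction to gluing an Eguchi-Hanson metric at a singular point \cite{biq}. Ozuch extended it to Gromov-Hausdorff limits with trees of K\"ahler bubbles \cite{ozu1,ozu2}. In \cite{ozu4}, he showed that a spherical or hyperbolic $4$-orbifold with a singularity $\RR^4/\mathbb Z_2$ has no desingularization, and conjectured the same for all groups. No tree can form at such a singularity, and this makes a real-analytic reduction available.

Huang and Ozuch proved that conjecture \cite{ho}. They showed that compact spherical and hyperbolic $4$-orbifolds are isolated, even among Einstein orbifolds. In higher dimensions, Yao \cite{yao} obtained the identity \eqref{obst} below when $\Lambda<0$ and the blow-up limit is smooth. He deduced that hyperbolic orbifolds with a singularity $\RR^n/\mathbb Z_2$ have no desingularization.

\subsection*{An obstruction at every singular point}
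Our main result holds for all Einstein orbifolds, all groups and all dimensions. It involves only the curvature at one point.

\begin{thm}\label{main}
For $n\ge4$ and $k\ge2$ there is $c(n,k)>0$ with the following property. If a compact $n$-orbifold with $\Ric(\g_o)=\Lambda\g_o$ has a desingularization, then at each singular point $p$, with local group $\Gamma$,
\[ |W_{\g_o}(p)|\ \ge\ c(n,|\Gamma|)\,|\Lambda|. \]
\end{thm}

\begin{cor}\label{cor sph}
In every dimension $n\ge4$, a singular compact spherical or hyperbolic orbifold has no desingularization.
\end{cor}

Theorem \ref{main} comes from an identity. Let $(N,\g_b)$ be the outermost bubble at $p$; it may itself be singular. In suitable coordinates at infinity,
\begin{equation}\label{ale}
(\g_b)_{ij}=\delta_{ij}+W^\infty_{ikjl}\frac{x^kx^l}{r^{n+2}}+O(r^{-n-\frac14}),\qquad
\V:=\lim_{R\to\infty}\Big(\vol_{\g_b}\{r\le R\}-\frac{\omega R^n}{n}\Big).
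\end{equation}
Here $W^\infty$ is an algebraic Weyl tensor, $\omega=\vol(\Sp^{n-1}/\Gamma)$, and $\{r\le R\}$ includes the compact part of $N$. The renormalized volume $\V$ and the tensor $W^\infty$ are those of Biquard-Hein \cite{bh} and Wang-Yin \cite{wy}. The neck between $N$ and $M_o$ identifies the cone at infinity of $N$ with the tangent cone at $p$.

\begin{thm}\label{thm obst}
For every desingularization and every singular point $p$, the outermost bubble at $p$ satisfies
\begin{equation}\label{obst}
\Lambda\V+\frac{\omega}{4n(n-2)}\,W^\infty_{ijkl}\,W_{\g_o}(p)_{ijkl}=0 .
\end{equation}
\end{thm}

For $n=4$ and a smooth bubble, this is the scaling obstruction of \cite{ozu4}. To deduce Theorem \ref{main}, we prove that $|W^\infty|\le C(n,\Gamma)|\V|$.

\begin{exmp}
There are K\"ahler-Einstein cubic surfaces converging to the Fubini-Study orbifold $\mathbb{CP}^2/\mathbb Z_3$ \cite{oss}. So positive sectional curvature is not an obstruction. The Sasaki-Einstein circle bundles over these surfaces converge to a round orbifold $\Sp^5/(\mathbb Z_3\times\mathbb Z_3)$, which is singular along circles. Corollary \ref{cor sph} therefore has no analogue for arbitrary smooth Einstein approximations of orbifolds with nonisolated singularities.
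\end{exmp}

\subsection*{Paths of Einstein metrics and Einstein constants}
Near a smooth Einstein metric, the moduli space is real-analytic \cite{koi}. Anderson asked how much of this structure survives near an orbifold \cite{andsurv}. We show that two of its consequences do.

\begin{thm}\label{thm path}
Let $(M_i,g_i)$ be a desingularization of $(M_o,\g_o)$.
\begin{enumerate}
\item After passing to a subsequence, the $M_i$ are diffeomorphic to one manifold $M$. There is a continuous path $(g_s)_{s\ge0}$ of Einstein metrics on $M$ which converges to $(M_o,\g_o)$ as $s\to\infty$ and forms the same tree of singularities as the subsequence.
\item For all large $i$, one has $\Lambda_i\vol(g_i)^{2/n}=\Lambda\vol(\g_o)^{2/n}$.
\end{enumerate}
\end{thm}

By compactness, $\Lambda\vol^{2/n}$ takes only finitely many values on closed Einstein $n$-manifolds with given bounds on $|\Lambda|$, the diameter, $\vol^{-1}$ and $\int|\Rm|^{n/2}$. With Myers' theorem and \cite{cn}, this gives the following.

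\begin{cor}
For each $v>0$, only finitely many numbers larger than $v$ are volumes of closed Einstein $4$-manifolds with $\Ric=3g$.
\end{cor}

\subsection*{Method and limitations}
The metrics on a tree have asymptotic expansions in the lengths of the necks, and these need not converge. Ordinary curve selection is therefore unavailable. We use instead the path selection theorem of the recent preprint \cite{oai}, recalled as Theorem \ref{selection}. We do not reprove it, and all the theorems above depend on it.

In \cite{oai}, that theorem yields an inequality for a renormalized Einstein-Hilbert functional on almost Ricci-flat ALE trees of dimension $4$. We take from that work the plan of complexifying the lengths, reducing to finitely many parameters, and integrating along a path of finite variation. Here we carry it out for exact Einstein metrics on closed manifolds of any dimension. Our expansions are obtained by a different argument, in which lengthening a neck is viewed as a contraction of a space of holomorphic maps (Appendix \ref{app}).

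The constant in Theorem \ref{main} is not explicit. We do not obtain the sharp condition that one expects in dimension $4$, and we do not remove the $L^{n/2}$ bound when $n\ge5$. See Questions \ref{q1} and \ref{q2}.

\section{Trees of singularities and gauges}

\begin{note}
Throughout, $\Gamma\subset O(n)$ is a nontrivial finite group acting freely on $\Sp^{n-1}$, $\e$ is the Euclidean metric, and $r=|x|$. Tensors on $\RR^n/\Gamma$ are invariant tensors written in Cartesian components, and integrals are taken on the quotient. On annuli, an estimate $T=O(f)$ includes the corresponding scale-invariant H\"older estimates on derivatives. The sign of the curvature is such that $R_{1212}>0$ on the sphere. We set $\kappa=\frac14$.
\end{note}

For $\sigma\notin\mathbb Z$, the Laplacian $\Delta_\e$ is an isomorphism from tensors that are $O(r^\sigma)$ on $\RR^n\setminus\{0\}$ to tensors that are $O(r^{\sigma-2})$. By splitting and extending the right-hand side, we get right inverses on annuli for any weight which is a sum of two such powers. Their norms do not depend on the annulus.

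\subsection{Trees and necks}
Fix a point $x_0$ of an Einstein orbifold and let $d=d(x_0,\cdot)$. Call a radius $\rho$ \emph{$\delta$-good} if there is an embedding of $\{\frac14<r<4\}/\Gamma$, with image containing $\{\frac\rho2\le d\le2\rho\}$, under which $\rho^{-2}g$ is $\delta$-close to $\e$ in $C^2$ and $d/\rho$ is $\delta$-close to $r$. A \emph{$\delta$-neck} is an annulus $\{\rho_1<d<\rho_2\}$ all of whose radii are $\delta$-good, with $|\Lambda|\rho_2^2\le\delta$. We allow $\rho_2=\infty$ if $\Lambda=0$.

\begin{thm}[\cite{and,bkn,ban}]\label{tree}
Every desingularization has a subsequence which is described by a finite rooted tree, as follows.
\begin{itemize}
\item The root is $(M_o,\g_o)$. The other vertices are nonflat Ricci-flat ALE orbifolds with one end. We write $\g_v$ for the metric at the vertex $v$.
\item Each singular point $\RR^n/\Gamma$ of a vertex is joined by an edge to one child, which is asymptotic to $\RR^n/\Gamma$.
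\item There are scales $\eps_v=\eps_{v,i}$, equal to $1$ at the root, such that $\eps_{v'}/\eps_v\to0$ whenever $v'$ is a child of $v$. The metrics $\eps_v^{-2}g_i$ converge smoothly to $\g_v$ on compact subsets of the regular part of $v$.
\item Given $\delta>0$, if these compact subsets and $i$ are large enough, the rest of $M_i$ is covered by disjoint $\delta$-necks, one for each edge.
\end{itemize}
\end{thm}

The next lemma is essentially contained in \cite{bkn,ban,ozu1}. We recall the argument because we need it in all dimensions.

\begin{lem}\label{chart}
There are $\delta_0,C>0$, depending only on $n$ and $\Gamma$, such that every $\delta_0$-neck has harmonic coordinates, with values in $\{C\rho_1\le r\le\rho_2/C\}/\Gamma$ and with $r$ comparable to $d$, in which
\[ g-\e=O\big((r/\rho_2)^{1/2}+(\rho_1/r)^{1/2}\big). \]
The bound on each derivative depends only on $n$, $\Gamma$ and the order of the derivative.
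\end{lem}

\begin{proof}
Patching the charts of the good radii gives a function $r$, comparable to $d$, for which $|\nabla r|-1$ and $r\Delta r-(n-1)$ are small. By the refined Kato inequality \cite[\S4]{bkn}, $f=|W|^{(n-3)/(n-1)}$ satisfies $\Delta f\ge-C|\Rm|f$ weakly. Fix a small $\eta>0$. If $\delta_0$ is small, $r^{-\eta}$ and $r^{2-n+\eta}$ are strict supersolutions. The maximum principle and elliptic regularity give $r^2\Rm=O(w_0)$, where $w_0=r/\rho_2+\rho_1/r$.

The universal cover of a dyadic annulus, rescaled to unit size, then has an orthonormal coframe whose covariant derivative is $O(w_0)$. This coframe is $dx+O(w_0)$ for a map $x$ to $\RR^n$, which is unique up to a Euclidean motion and $O(w_0)$. Averaging over the finite deck group makes $x$ equivariant. Consecutive charts differ by an isometry of $\RR^n/\Gamma$ up to $O(w_0)$. Composing with these isometries and interpolating gives one chart with $g-\e=O(w_0)$.

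Finally $\Delta_gx=O(r^{-1}w_0^{1/2})$. On the part of the neck where $w_0$ is small, $\Delta_g$ is a small perturbation of $\Delta_\e$. So we can solve $\Delta_g(x+\xi)=0$ with $\xi=O(rw_0^{1/2})$.
\end{proof}

After passing to a subsequence, these charts converge at the scales of the two adjacent vertices. This gives a harmonic chart on every end of the regular part of every vertex. At a singular point, this chart extends smoothly to the origin of the local cover, and $\g_v=\e$ there.

Put $\tau=\log r$ on ALE ends and $\tau=-\log r$ near singular points, and extend $\tau$ to a proper function on the regular part of each vertex. We identify $M_i$ with the manifold obtained by truncating the ends and gluing them by the dilations $x_v=(\eps_{v'}/\eps_v)x_{v'}$. On a neck, $\tau$ denotes the smaller of the two functions, and $g_i-\e=O(e^{-\tau/2})$.

\subsection{A global gauge}
On each vertex, fix a torsion-free connection $\bar\nabla$ which agrees with the flat connection of the charts for large $\tau$. Define DeTurck's vector field
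\[ V(g)=\tr_g(\nabla^g-\bar\nabla). \]
On the ends, its components are $-\Delta_gx^k$. In particular $V(\g_v)$ has compact support.

\begin{lem}\label{gauge}
There are finitely many smooth vector fields $Z_\alpha$, compactly supported in the regular parts of the vertices, such that the identifications can be chosen with the following properties. We still have $\eps_v^{-2}g_i\to\g_v$ smoothly on compact sets, we have $g_i-\e=O(e^{-\tau/3})$ on the necks, and on the part of $M_i$ belonging to $v$,
\[ V(\eps_v^{-2}g_i)=V(\g_v)+\sum_\alpha z_{i,\alpha}Z_\alpha,\qquad z_i\to0 . \]
\end{lem}

\begin{proof}
We seek a diffeomorphism $\exp^{\bar\nabla}\xi$. Measure $\xi$ by a high Sobolev norm of $e^{\tau/3}r^{-1}\xi$ on the cylindrical ends. Measure right-hand sides $f$ by the norm of $e^{\tau/3}rf$, with two derivatives less. These norms are invariant under the gluing dilations.

On a vertex, the linearization $\xi\mapsto DV_{\g_v}(\mathcal L_\xi\g_v)$ is elliptic and asymptotic to $\Delta_\e$. The weights are not indicial, so it is Fredholm \cite{lm}. Compactly supported fields are dense, so finitely many of them, the $Z_\alpha$, span a complement of its range. After adding the unknowns $z_\alpha$, it has a bounded right inverse.

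On $M_i$, split $f$ at the middle of each neck and apply these right inverses. Cut off each solution halfway between the middle and the far end of the neck. At that place the weight of the glued manifold is smaller than that of the vertex by a factor tending to $0$. So the errors due to the cutoffs tend to $0$ in operator norm. The coefficients of the linearization at $g_i$ converge uniformly to those of the vertex on the supports. We obtain uniformly bounded right inverses on $M_i$.

The initial error $V(\eps_v^{-2}g_i)-V(\g_v)$ is supported in a fixed compact set and tends to $0$. The nonlinear terms satisfy uniform quadratic estimates, because the weights are bounded below and all derivatives of $g_i$ are controlled. The contraction principle gives a solution with $(\xi_i,z_i)\to0$. Elliptic regularity bounds its higher derivatives.
\end{proof}

\section{Paths of Einstein metrics}

\subsection{Path selection}
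Let $Q(A,c)=\{L\in\mathbb C:\ \re L>A,\ |\im L|<c(\re L)^2\}$. Consider holomorphic functions $P(L_1,\dots,L_k,\zeta)$ which are real at real points, where $\zeta$ lies near $0\in\mathbb C^q$. In \cite[\S3]{oai}, a family of such functions is called \emph{admissible} if the following conditions hold for its members and, recursively, for all the coefficients in (b).
\begin{enumerate}
\item[(a)] They are bounded on a product of regions $Q(A,c)$, locally uniformly in $\zeta$.
\item[(b)] In each $L_j$ they have an expansion $\sum_de^{-dL_j}\sum_{l\le l_d}L_j^lP_{dl}$. The $P_{dl}$ depend on the other variables, $d$ runs over a locally finite subset of $[0,\infty)$, and $l_0=0$. The terms with $d\le B$ leave a remainder $O(e^{-B'\re L_j})$ with $B'>B$, on possibly smaller regions and locally uniformly in $\zeta$.
\item[(c)] All the coefficients obtained by expanding in a given set of lengths are holomorphic on one common domain. This domain is a product of half-strips in the other lengths and a neighborhood in $\zeta$.
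\item[(d)] If some of the lengths satisfy $\re L_j=c_jU+o(U)$ with $c_j>0$, the iterated expansion can be grouped by the weights $\sum c_jd_j$. Each cutoff then leaves a remainder of strictly smaller exponential order in $U$.
\end{enumerate}

\begin{thm}[Path selection, {\cite[\S3]{oai}}]\label{selection}
Suppose that a finite Boolean combination of conditions $P>0$, $P=0$, $P<0$ on a finite admissible family holds along a real sequence with all $L_j\to+\infty$ and $\zeta\to0$. Then it holds along a real-analytic path $(L(s),\zeta(s))$, defined for large $s$, which has the same limits and whose coordinates are all eventually monotone or constant.
\end{thm}

We apply this to one kind of function. Call a Banach-valued holomorphic function $\sigma$ on some $Q(A,c)$ \emph{expandable} if, for every $B$, it equals a finite sum of terms
\begin{equation}\label{terms}
L^le^{-dL}\sigma_{dl},\qquad d\in\{\kappa,2\kappa,\dots\},\quad l\in\mathbb N,
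\end{equation}
up to $O(e^{-B\re L})$ on a smaller quadratic region. Such a function tends to $0$. By Cauchy's formula, $\sigma'(L)=O(e^{-L/5})$ for real $L$.

\begin{lem}\label{composite}
Let $\sigma_1,\dots,\sigma_k$ be expandable, and let $\Phi$ be holomorphic near the origin. Assume that they all commute with complex conjugation. Then the functions $\Phi(\zeta,\sigma_1(L_1),\dots,\sigma_k(L_k))$ are admissible.
\end{lem}

\begin{proof}
Choose a product of balls on which $\Phi$ is bounded; this gives (a). Taylor's formula in $\sigma_j$ gives (b). Each coefficient is a finite sum of derivatives of $\Phi$ at $\sigma_j=0$, evaluated on fixed vectors. It is a bounded holomorphic function on the same balls in the other variables. This gives (c) and the recursion. Taylor's formula in several of the $\sigma_j$ at once gives (d).
\end{proof}

\subsection{The Einstein equation on a neck}
On a neck we use the elliptic system
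\begin{equation}\label{red}
\Ric(g)-\tfrac12\mathcal L_{V(g)}g=\Lambda g .
\end{equation}
Its principal part is $-\frac12g^{ab}\partial_a\partial_bg$. The remaining terms on the left are quadratic in $\partial g$.

Let $t=\log r+\mathrm{const}$ range over $[-L,L]$. Put $h=g-\e$ and $\lambda=\Lambda r^2$. To keep track of the volume, let $\nu$ solve $\nu'=-n\nu+\int_{\Sp^{n-1}/\Gamma}(\sqrt{\det g}-1)$. The volume of the neck is then its Euclidean volume plus the increment of $r^n\nu$.

Set $Y=(h,\partial_th,\lambda,\nu)$ and $X^s=H^{s+1}\times H^s\times\mathbb C^2$, with Sobolev spaces on the sphere. Fix $m=n+10$. Solving \eqref{red} for $\partial_t^2h$ gives an autonomous equation
\begin{equation}\label{ode}
Y'=\mathsf AY+\mathsf N(Y)Y .
\end{equation}
Here $\mathsf N$ is holomorphic from a ball of $X^m$ to the bounded operators $X^{m+1}\to X^m$, and $\mathsf N(0)=0$.

On spherical harmonics of degree $j$, the eigenvalues of $\mathsf A$ are $j$ and $2-n-j$. The variables $\lambda$ and $\nu$ add the eigenvalues $2$ and $-n$. They are coupled only to the degree $0$, and $0,2-n,2,-n$ are distinct. So $\mathsf A$ is diagonal with integer eigenvalues. We use equivalent norms $|\cdot|_s$ in which its eigenspaces are orthogonal and $|Y|_{s+1}^2=|Y|_s^2+|\mathsf AY|_s^2$. Let $\Pi_-,\Pi_0,\Pi_+$ be the projections on the negative, zero and positive eigenspaces.

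For $a=(a_-,a_0,a_+)\in X^{m+1/2}$, impose
\begin{equation}\label{bc}
\Pi_-Y(-L)=a_-,\qquad \Pi_0Y(0)=e^{-\kappa L}a_0,\qquad \Pi_+Y(L)=a_+ .
\end{equation}
With $w=e^{-\kappa(L-|t|)}$, define
\[ \|Y\|=\sup_t w^{-1}|Y|_{m+1/2}+\|w^{-1}Y\|_{L^2X^{m+1}} . \]
Write $B_\delta$ for the complex ball of radius $\delta$ in $X^{m+1/2}$, and $H^\infty(B_\delta)$ for the Banach space of bounded holomorphic maps on it, with the appropriate target.

\begin{prop}\label{neck}
There are $\delta_1,\delta,C>0$ such that, for all large real $L$ and all $a\in B_\delta$, the problem \eqref{ode}, \eqref{bc} has a unique solution with $\|Y\|\le\delta_1$. This solution satisfies $\|Y\|\le C|a|$. It depends analytically on $(L,a)$ after the interval is locally reparametrized to a fixed one. Moreover, let
\[ T(L):\ a\longmapsto\big(Y(\pm L),\,Y(\pm(L-1))\big). \]
Then there is $T_\infty\in H^\infty(B_\delta)$ such that $T(L)-T_\infty$ extends to an expandable function with values in $H^\infty(B_\delta)$, which commutes with conjugation.
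\end{prop}

The proof is given in Appendix \ref{app}.

\subsection{Reduction to finitely many parameters}
Take a desingularization in the gauge of Lemma \ref{gauge}. Choose $\tau_0$ so large that $\bar\nabla$ is flat, and $V(\g_v)$ and the $Z_\alpha$ vanish, on $\{\tau\ge\tau_0-1\}$. For the edge $j$ from $v$ to $v'$, define $L_j$ by
\[ \eps_{v'}=e^{-2L_j-2\tau_0}\eps_v . \]
The corresponding component of $\{\tau\ge\tau_0\}$ is a neck $t\in[-L_j,L_j]$.

On this neck, $g_i$ gives a solution $Y=O(e^{-\tau/3})$ of \eqref{ode}, where we take $\nu(-L_j)=0$. If $\tau_0$ is large, it is the solution of Proposition \ref{neck} for its own data $a_{j,i}$. These data converge in $B_\delta$. Indeed, the component $a_0$ tends to $0$ because $\kappa<\frac13$, and the others converge by smooth convergence on compact sets and dominated convergence. The limit is $O(e^{-\tau_0/3})$.

Let $K_v=\{\tau\le\tau_0+1\}$ in the vertex $v$. Our unknown is
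\[ y=\big((g^v)_v,(a_j)_j,\Lambda,z\big),\qquad g^v\in H^{m+2}(K_v). \]
Let $\Psi$ be the Hilbert-space-valued map with the following components.
\begin{enumerate}
\item[(i)] The tensor $\Ric(g^v)-\Lambda\eps_v^2g^v\in H^m$ and the field $V(g^v)-V(\g_v)-\sum z_\alpha Z_\alpha\in H^{m+1}$.
\item[(ii)] At each end of each neck, the difference between the pair $(h,\partial_th)$ given by $T(L_j)(a_j)$ and the Cauchy data of the adjacent $g^v-\e$ on $\{\tau=\tau_0\}$.
\item[(iii)] At distance one from that end, the difference between the $h$ given by $T(L_j)(a_j)$ and $g^v-\e$ on $\{\tau=\tau_0+1\}$.
\item[(iv)] For each edge, the number $\lambda(L_j)-\Lambda\eps_v^2e^{-2\tau_0}$, where $v$ is the parent.
\end{enumerate}
The lengths enter only through the expandable functions $\sigma_j=(T(L_j)-T_\infty,e^{-L_j})$, and $\Psi$ is holomorphic in $(y,\sigma)$. The metrics $g_i$ give zeros $(y_i,\sigma(L^{(i)}))$ of $\Psi$, which converge to a zero $(y_\infty,0)$.

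Conversely, a real zero near $(y_\infty,0)$ gives an Einstein metric. Use $\eps_v^2g^v$ on $\{\tau\le\tau_0\}$ and the solutions of Proposition \ref{neck} on the necks. By (i), (ii) and (iv), the result is a weak solution of \eqref{red} on $\{\tau>\tau_0-1\}$, of class $C^1\cap H^2$. Hence it is real-analytic there. Its field $V$ vanishes on an open subset of each component, so it vanishes on the necks. The metric is therefore smooth and Einstein. Its volume is a holomorphic function of $(y,\sigma)$, thanks to the variable $\nu$.

\begin{lem}
The operator $D=D_y\Psi(y_\infty,0)$ has finite-dimensional kernel and closed range.
\end{lem}

\begin{proof}
It suffices to bound $\dot y$ by $\|D\dot y\|$ plus compact terms. The compact terms are the $L^2$ norms of the $\dot g^v$ and finitely many linear forms. A combination of the two linearized operators in (i) is $-\frac12\Delta$ plus lower order terms. The sphere $\{\tau=\tau_0\}$ is interior to $K_v$, so interior estimates bound the Cauchy data of $\dot g^v$ on it. By (ii) and \eqref{bc}, this bounds $\dot a_j$, up to finitely many linear forms. By (iii), it then bounds $\dot g^v$ on $\partial K_v$ in $H^{m+3/2}$. The estimate for the Dirichlet problem concludes the proof.
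\end{proof}

Project the equation $\Psi=0$ orthogonally on the range of $D$. By the implicit function theorem, the solutions of the projected equation near $(y_\infty,0)$ form a holomorphic family $y(\zeta,\sigma)$, where $\zeta\in\ker D$. In particular $y_i=y(\zeta_i,\sigma(L^{(i)}))$ with $\zeta_i\to0$.

Extend the scalar product bilinearly and put $P=\langle\Psi,\Psi\rangle$ on this family. At real points, $P=0$ if and only if $\Psi=0$. By Lemma \ref{composite}, the functions $P$, $\Lambda$ and $F=\Lambda\vol^{2/n}$ are admissible.

\begin{proof}[Proof of Theorem \ref{thm path}]
Apply Theorem \ref{selection} to the condition $P=0$. We obtain Einstein metrics $g_s$ with $y(s)\to y_\infty$ and all $L_j(s)\to\infty$. Stretching the middles of the necks places them on a fixed manifold, where they depend differentiably on $s$ in $C^1\cap H^2$. They form the same tree, by the convergence on the $K_v$ and the bound on $\|Y\|$. This proves (1).

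Suppose that (2) fails. Pass to a subsequence on which $F(g_i)\ne F(\g_o)$, and select a path on which $P=0$ and $F\neq F(\g_o)$. Up to a constant factor, $F(g_s)$ is the normalized Einstein-Hilbert functional of $g_s$. Einstein metrics are critical points of this functional, so $F(g_s)$ is constant. It also converges to $F(\g_o)$, which is a contradiction.
\end{proof}

We record one more property of the selected path. Since its coordinates are monotone,
\begin{equation}\label{mu}
\|\partial_sy\|\le C\mu(s),\qquad \mu:=|\zeta'|+\sum_je^{-L_j/5}|L_j'|,\qquad \int^\infty\mu\,ds<\infty .
\end{equation}

\section{Asymptotics of Ricci-flat ALE orbifolds}

\subsection{The leading term}
Let $\mathsf Bh=\dv h-\frac12d\tr h$ be the linearization of $V$ at $\e$. Put $\phi=r^{2-n}$.

\begin{lem}\label{modes}
Let $H$ be a homogeneous, harmonic, $\Gamma$-invariant symmetric $2$-tensor with $\mathsf BH=0$. If its degree is $2-n$ or $1-n$, then $H=0$. If its degree is $-n$, then
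\begin{equation}\label{H}
H=H^W+\mathcal L_\xi\e,\qquad H^W_{ij}=W^\infty_{ikjl}\frac{x^kx^l}{r^{n+2}}=\frac{W^\infty_{ikjl}\,\partial_k\partial_l\phi}{n(n-2)},
\end{equation}
where $W^\infty$ is a Weyl tensor and $\xi=M\nabla\phi$ for a constant matrix $M$.
\end{lem}

\begin{proof}
Write $H-\frac12(\tr H)\e=U(\partial)\phi$, where $U$ is a homogeneous polynomial with values in symmetric matrices. We may take $U$ invariant. The condition $\mathsf BH=0$ says that $|\eta|^2$ divides $U(\eta)\eta$.

If $U$ has degree $0$, this forces $U=0$. If it has degree $1$, then $U(\eta)\eta=|\eta|^2u$ for an invariant vector $u$, so $u=0$. The coefficients $U_{ijk}$ are then symmetric in $ij$ and antisymmetric in $jk$, and hence vanish.

If $U$ has degree $2$, then $U(\eta)\eta=|\eta|^2M\eta$ for a matrix $M$. The gauge term $\mathcal L_{M\nabla\phi}\e$ corresponds to
\[ U_M=M\eta\otimes\eta+\eta\otimes M\eta-\langle\eta,M\eta\rangle\e , \]
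and $(U-U_M)(\eta)\eta=0$. So $U-U_M=C_{ikjl}\eta_k\eta_l$ for an algebraic curvature tensor $C$. The Ricci part of $C$ contributes $|\eta|^2S-U_S$ for a symmetric matrix $S$, and this is again a gauge term. Averaging over $\Gamma$ makes the decomposition invariant.
\end{proof}

Let $\g_b=\e+h$ be Ricci-flat, in a harmonic chart at infinity with $h=O(r^{-1/2})$. If $h=O(r^{-\sigma})$, then $\Delta_\e h=O(r^{-2\sigma-2})$ and $\mathsf Bh=O(r^{-2\sigma-1})$. So the decay exponent almost doubles, up to homogeneous harmonic terms annihilated by $\mathsf B$. As in \cite{bkn}, iteration and Lemma \ref{modes} give
\begin{equation}\label{expb}
\g_b=\e+H+O(r^{-n-\kappa}),
\end{equation}
with $H$ as in \eqref{H}. The constants, including the size of $H$, are controlled by the initial bound on $h$.

In the chart $x+\xi$, the expansion takes the form \eqref{ale}. The renormalized volume $\V_x$ computed with the spheres of the harmonic chart is therefore
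\begin{equation}\label{Vx}
\V_x=\V+\int_{\Sp^{n-1}/\Gamma}\langle\xi,\partial_r\rangle .
\end{equation}

\subsection{The renormalized volume controls the asymptotic curvature}
The sign of $\V$ in the next statement is due to \cite{bh,wy}. The inequality is a quantitative form of their rigidity statement.

\begin{prop}\label{ineq}
Let $(N,\g_b)$ be a bubble in Theorem \ref{tree}, asymptotic to $\RR^n/\Gamma$. Then $\V<0$ and $|W^\infty|\le C(n,\Gamma)|\V|$.
\end{prop}

\begin{proof}
Put $v(\rho)=\omega\rho^n/n$, and define $\rho_0\ge0$ by $v(\rho_0)=\max(-\V,0)$. We first find $x_0\in N$ such that
\begin{equation}\label{balls}
v(\rho)\le\vol B(x_0,\rho)\le v(\rho+\rho_0)\quad\text{for all }\rho>0 .
\end{equation}
The lower bound is the Bishop-Gromov inequality.

For the upper bound, use the chart \eqref{ale}. The tensor $H^W$ is traceless and annihilates $\partial_r$. So the sphere $\{r=R\}$ has area $\omega R^{n-1}(1+O(R^{-n-\kappa}))$, and its mean curvature is at least $(n-1)/R'$ with $R'=R(1+O(R^{-n-\kappa}))$. Let $d$ be the distance to this sphere from inside. Minimizing geodesics do not pass through singular points, so the Heintze-Karcher comparison \cite{hk} applies. For fixed $\rho$ and $R\to\infty$, it gives
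\[ \vol\{d\le R'-\rho\}\le v(R)-v(\rho)+o(1),\qquad \vol\{d\ge R'-\rho\}\le v(\rho)+o(1). \]
The total volume is $v(R)+\V+o(1)$. So for $\rho_1>\rho_0$, the first inequality provides a point $x_R$ with $d(x_R)>R'-\rho_1$. These points stay in a compact set, since $d\le R-r+C$ on the end. The second inequality gives $\vol B(x_R,\rho)\le v(\rho+\rho_1)+o(1)$. Letting $R\to\infty$ and then $\rho_1\to\rho_0$ proves \eqref{balls}.

If $\rho_0=0$, then $N$ is a cone. It is then flat, since its curvature decays faster than quadratically. Hence $\V<0$, and we rescale so that $\rho_0=1$.

Fix $\delta\le\delta_0$, small in terms of $n$ and $\Gamma$. We claim that all radii $\rho\ge A(n,\Gamma)$ about $x_0$ are $\delta$-good. In each bubble all large radii are good. If the claim fails, there is a sequence of bubbles in which the supremum $A_j$ of the bad radii tends to infinity. Rescale the distances by $A_j^{-1}$ and pass to a limit. The limit is a noncollapsed limit of smooth Einstein manifolds with $\Lambda\to0$. By \eqref{balls} and \cite{col,cc}, it is a metric cone.

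Outside the ball of radius $2$, this cone is smooth and close to $\RR^n/\Gamma$. Its link is an Einstein manifold whose curvature is close to $1$, hence equal to $1$. For small $\delta$, the cone is therefore $\RR^n/\Gamma$. The convergence is smooth away from the vertex by \cite{col,and90}. This contradicts the existence of bad radii tending to $1$, and proves the claim.

Lemma \ref{chart} and \eqref{expb} now give $\limsup_{r\to\infty}r^{n+2}|\Rm|\le C(n,\Gamma)$. In the chart \eqref{ale}, the radial curvature $\Rm(\cdot,\partial_r,\cdot,\partial_r)$ has leading term $-\frac12n(n-1)r^{-2}H^W$. So $|W^\infty|\le C(n,\Gamma)$. This is the result, because $W^\infty$ and $\V$ scale in the same way.
\end{proof}

\section{Obstruction to the desingularization}

We now prove Theorem \ref{thm obst}. We may assume that $\Lambda_i=\Lambda$ for all $i$. This follows by rescaling if $\Lambda\ne0$, and from Theorem \ref{thm path} if $\Lambda=0$. Select a path $g=g_s$ on which $P=0$ and the Einstein constant equals $\Lambda$.

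Consider the neck at $p$, of half-length $L(s)$. Rescale so that it is $\{\eps\le r\le1\}$, where $\eps=e^{-2L}$ decreases to $0$. Normalize the bubble by $\g_b=\lim\eps^{-2}g$. The identity \eqref{obst} is invariant under these rescalings. On the neck,
\[ g-\e=O(\delta w),\qquad w=r^\kappa+(\eps/r)^\kappa,\qquad|\Lambda|\le\delta , \]
and $\delta$ is as small as we wish if $\tau_0$ was chosen large. In this section, estimates on metrics are in scaled $C^{4,\alpha}$ norms.

\subsection{Comparison with a metric on the ball}
Let $G=G_s$ be the solution of \eqref{red} on the unit ball which is close to $\e$ and equals $g$ on the unit sphere. It is given by the implicit function theorem. It is $\Gamma$-invariant, it converges to $\g_o$, and $\partial_sG=O(\mu)$ by \eqref{mu}. It need not be Einstein. Put $k=g-G$ on the neck.

\begin{lem}\label{compare}
We have $k=\eps^nH_s+O((\eps/r)^nw)$, where $H_s$ is harmonic and homogeneous of degree $-n$, and converges to the tensor $H$ of \eqref{expb}. Moreover $\Ric(G)-\Lambda G=O(\eps^n)$ on the ball.
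\end{lem}

\begin{proof}
Subtracting the equations for $g$ and $G$ gives a linear equation for $k$, which is an $O(\delta)$ perturbation of $\Delta_\e k=0$ in scaled norms. The barrier $r^{-1}$ and the condition $k=0$ on $\{r=1\}$ give $k=O(\delta\eps/r)$. Evaluating at $r=\sqrt\eps$ shows that $G(0)-\e=O(\delta\eps^{\kappa/2})$. Hence $G-\e=O(\delta w)$ on the neck.

Let $\mathcal N<\infty$ be the norm of $(r/\eps)^nk$ on the neck, and put $\beta=1+\delta\mathcal N$. Then $\Delta_\e k=O(\delta\mathcal Nr^{-2}(\eps/r)^nw)$. Choose $k_1=O(\delta\mathcal N(\eps/r)^nw)$ with $\Delta_\e k_1=\Delta_\e k$. The harmonic tensor $k-k_1$ is $O(\beta)$ on $\{r=\eps\}$ and $O(\beta\eps^n)$ on $\{r=1\}$. Expanding it in spherical harmonics gives
\begin{equation}\label{dec}
k=k_1+u+P_0+P_1+P_2+O\big(\beta(\eps/r)^{n+1}\big).
\end{equation}
Here $P_j$ is harmonic and homogeneous of degree $2-n-j$, $P_2=O(\beta(\eps/r)^n)$, and $u$ is harmonic on the ball. Let $\pi$ be the sum of the sizes of $P_0$ and $P_1$ on the unit sphere. The boundary condition at $r=1$ gives $u=O(\pi+\beta\eps^n)$ on the ball. Therefore
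\begin{equation}\label{N}
\mathcal N\le C(\beta+\eps^{-n}\pi).
\end{equation}

We bound $\pi$ by means of the gauge. The Bianchi identity applied to \eqref{red} gives $\Delta_GV(G)+\Ric_G(V(G))=0$. On the unit sphere, $V(G)=V(G)-V(g)=O(\mathcal N\eps^n)$. So $V(G)=O(\mathcal N\eps^n)$ on the whole ball. On the neck,
\[ \mathsf Bk=-V(G)+O\big(\delta\mathcal Nr^{-1}(\eps/r)^n\big). \]
By Lemma \ref{modes}, $\mathsf B$ is injective on the two spaces containing $P_0$ and $P_1$. Their images lie in different spherical harmonics. Evaluating on a sphere of fixed small radius $r_0$, we get
\[ c\,\pi r_0^{1-n}\le C\pi+C\mathcal N\eps^n+C(r_0)\beta\eps^n , \]
where $c$ and $C$ do not depend on $r_0$. With \eqref{N}, this gives
\[ \mathcal N\le Cr_0^{n-1}\mathcal N+C(r_0)(1+\delta\mathcal N). \]
Choosing first $r_0$ and then $\delta$ small, we conclude that $\mathcal N\le C$ and $\pi\le C\eps^n$.

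The expansion of $k$ follows from \eqref{dec}, with $H_s=\eps^{-n}P_2$. Dilating it by $\eps^{-1}$ and letting $s\to\infty$ shows that every limit of $H_s$ is $H$. The last assertion follows from the bound on $V(G)$.
\end{proof}

\subsection{The action along the path}
Define
\[ \E(g)=\Ric(g)-\tfrac12\mathrm R_gg+\tfrac{n-2}2\Lambda g,\qquad I(g,\Omega)=\int_\Omega(\mathrm R_g-(n-2)\Lambda)\,dv_g . \]
The first variation of $I$ in the direction $h$ is
\begin{equation}\label{var}
-\int_\Omega\langle\E(g),h\rangle\,dv_g+\int_{\partial\Omega}\theta_g(h),\qquad
\theta_g(h)=(\dv_gh-d\tr_gh)(\mathbf n)\,dA_g ,
\end{equation}
where $\mathbf n$ is the outward normal. Let $S_\rho=\{r=\rho\}$. Let $\Omega_\rho\subset M$ be the domain bounded by $S_\rho$ which contains the tree at $p$, and let $B_\rho=\{r\le\rho\}/\Gamma$. Set
\[ D_\rho(s)=I(g,\Omega_\rho)-I(G,B_\rho)-\int_{S_\rho}\theta_G(k). \]

The next lemma is the place where a path, and not just a sequence, is needed.

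\begin{lem}\label{action}
For each fixed $\rho\in(0,1]$, one has $D_\rho=o(\eps^n)$.
\end{lem}

\begin{proof}
Since $\E(g)=0$, formula \eqref{var} gives
\[ \partial_sD_1=\int_{B_1}\langle\E(G),\partial_sG\rangle\,dv_G+\int_{S_1}\Big(\theta_g(\partial_sg)-\theta_G(\partial_sg)-(\partial_s\theta_G)(k)\Big). \]
By Lemma \ref{compare} and \eqref{mu}, this is $O(\eps^n\mu)$. Moreover $D_1\to0$ as $s\to\infty$. Since $\eps$ decreases,
\[ |D_1(s)|\le C\eps(s)^n\int_s^\infty\mu=o(\eps(s)^n). \]
Taylor's formula and \eqref{var} on the annulus $\{\rho\le r\le1\}$ give $D_1-D_\rho=O(\eps^{2n})$.
\end{proof}

\subsection{Computation of the obstruction}

\begin{proof}[Proof of Theorem \ref{thm obst}]
Along a sequence $s\to\infty$, the tensors $\eps^{-n}k$ converge on the punctured ball to
\[ k_\infty=H+O(r^{\kappa-n}). \]
Let $\E'$ be the linearization of $\E$ at $\g_o$. By Lemma \ref{compare}, $\E'(k_\infty)$ is bounded.

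\emph{The volume term.} On the neck, $\sqrt{\det g}-\sqrt{\det G}=\frac12\eps^n\tr_\e H_s+O((\eps/r)^nw)$. The first term has mean zero on spheres. Split $\Omega_\rho$ at $r=\eps R$, let $s\to\infty$, and then let $R\to\infty$. Every limit of $\eps^{-n}(\vol_g\Omega_\rho-\vol_GB_\rho)$ is then $\V_x+O(\rho^\kappa)$. Since $\mathrm R_g=n\Lambda$ and $\mathrm R_G=n\Lambda+O(\eps^n)$, Lemma \ref{action} yields
\begin{equation}\label{flux1}
2\Lambda\V_x=\int_{S_\rho}\theta_{\g_o}(k_\infty)+O(\rho^\kappa).
\end{equation}

\emph{The flux.} Let $\chi=\chi_0(r/\rho)$ vanish for $r\le\rho/2$ and equal $1$ for $r\ge3\rho/4$. For any $h$,
\[ \tr\E'(h)=-\tfrac{n-2}2\big(\dv(\dv h-d\tr h)-\Lambda\tr h\big). \]
Also $\int_{B_\rho}\chi\tr k_\infty=O(\rho^\kappa)$, because $\tr_\e H$ has mean zero on spheres. Hence
\[ \frac{n-2}2\int_{S_\rho}\theta_{\g_o}(k_\infty)=-\int_{B_\rho}\langle\E'(\chi k_\infty),\g_o\rangle+O(\rho^\kappa). \]
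As in \cite{ozu4}, we use a Pohozaev identity. Let $X$ be the radial field of normal coordinates at $p$. Then
\[ \tfrac12\mathcal L_X\g_o=\g_o+H_2+O(r^3),\qquad (H_2)_{ij}=-\tfrac13R_{ikjl}(p)x^kx^l . \]
The tensor $\E'(\chi k_\infty)$ is divergence-free, so
\[ \int_{B_\rho}\langle\E'(\chi k_\infty),\tfrac12\mathcal L_X\g_o\rangle=\int_{S_\rho}\E'(k_\infty)(X,\mathbf n)=O(\rho^n). \]
Let $\E'_\e$ be the linearization of $\Ric-\frac12\mathrm Rg$ at $\e$. Combining the last identities with \eqref{flux1} and letting $\rho\to0$, we obtain
\begin{equation}\label{flux2}
(n-2)\Lambda\V_x=\int\langle\E'_\e(\chi H),H_2\rangle\,dv_\e .
\end{equation}
The integrand has compact support, and the integral does not depend on $\rho$.

\emph{Evaluation.} The operator $\E'_\e$ is formally self-adjoint, and $\E'_\e(H_2)=-\frac{n-2}2\Lambda\e$. So for a compactly supported tensor $q$,
\begin{equation}\label{cpt}
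\int\langle\E'_\e(q),H_2\rangle=-\frac{n-2}2\Lambda\int\tr q .
\end{equation}
We treat the two terms of \eqref{H} separately.

The tensor $\chi\mathcal L_\xi\e$ differs from $\mathcal L_{\chi\xi}\e\in\ker\E'_\e$ by $q=-d\chi\otimes\xi-\xi\otimes d\chi$. By \eqref{cpt} and \eqref{Vx}, its contribution to \eqref{flux2} is
\[ (n-2)\Lambda\int d\chi(\xi)=(n-2)\Lambda(\V_x-\V). \]

By \eqref{cpt} again, we may replace $\chi H^W$ by $W^\infty_{ikjl}\partial_k\partial_l(\chi\phi)/(n(n-2))$, since both tensors are traceless. The new tensor is also divergence-free, so $\E'_\e$ acts on it as $-\frac12\Delta_\e$. Integrate by parts and use $\int\Delta_\e(\chi\phi)=-(n-2)\omega$. The contribution is
\[ \frac{\omega}{2n}W^\infty_{ikjl}\,\partial_k\partial_l(H_2)_{ij}=-\frac{\omega}{6n}W^\infty_{ikjl}(R_{ikjl}+R_{iljk})=-\frac{\omega}{4n}W^\infty_{ijkl}W_{\g_o}(p)_{ijkl} , \]
where the last equality uses the first Bianchi identity. Substituting both contributions in \eqref{flux2} gives \eqref{obst}.
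\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor sph}]
By \eqref{obst} and Proposition \ref{ineq},
\[ |\Lambda||\V|\le C(n,\Gamma)\,|\V|\,|W_{\g_o}(p)|,\qquad \V\ne0 . \]
There are finitely many conjugacy classes of subgroups of $O(n)$ of a given order, so the constant may be taken to depend only on $n$ and $|\Gamma|$. A spherical or hyperbolic orbifold has $W=0$ and $\Lambda\neq0$, which gives the corollary.
\end{proof}

\subsection{Remaining questions}
In dimension $4$, if all the bubbles are K\"ahler for the same orientation, then the curvature operator at each singular point has a kernel \cite{ozu2}. This is the natural sharp form of Theorem \ref{main}, and we have not proved it for arbitrary bubbles.

\begin{quest}\label{q1}
If an Einstein $4$-orbifold has a desingularization, must its curvature operator have a kernel at each singular point? Can $c(4,k)$ at least be taken independent of $k$?
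\end{quest}

\begin{quest}\label{q2}
Does Corollary \ref{cor sph} hold for $n\ge5$ without the bound on $\int|\Rm|^{n/2}$? The bubbles may then have singularities which are not isolated quotient singularities, and Theorem \ref{tree} no longer applies.
\end{quest}

\appendix
\section{Dependence on the length of a neck}\label{app}

We prove Proposition \ref{neck}. The use of complex times near a saddle point goes back to Ilyashenko \cite{ily}.

\subsection{Complex lengths}
For $\ell\ge2$, put $w(u)=e^{-\kappa(\ell-|u|)}$ on $[-\ell,\ell]$, and define $\|Y\|$ with this weight. Let $\mathcal G_\ell$ be the set of $C^1$ contours $\gamma:[-\ell,\ell]\to\mathbb C$ such that
\[ \gamma(0)=0,\quad \gamma(\ell)=-\gamma(-\ell)=:L,\quad \re L>\ell-1,\quad \re\gamma'>\tfrac12,\quad |\gamma'|<2/w . \]
It is a convex open subset of a complex Banach space. We solve
\[ \partial_uY=\gamma'\big(\mathsf AY+\mathsf N(Y)Y\big), \]
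with the conditions \eqref{bc} imposed at $u=-\ell,0,\ell$.

Consider first $\partial_uY=\gamma'\mathsf AY+f$. For an eigenvalue $j\neq0$, integrate from the end at which the datum is prescribed. The kernel is bounded by $e^{-|j||u-u'|/2}$, and by $e^{-|j||u-u'|/4}$ after conjugation by $w$. By Young's inequality we gain a factor $|j|^{-1}$ in $L^2$ and a factor $|j|^{-1/2}$ in $L^\infty$. For $j=0$, integrate from $u=0$; the conjugated kernel is bounded by $e^{-\kappa|u-u'|}$. Hence
\[ \|Y\|\le C\big(|a|+\|w^{-1}f\|_{L^2X^m}\big), \]
uniformly in $\ell$ and $\gamma$.

Since $|\gamma'|w<2$, we have $\|w^{-1}\gamma'\mathsf N(Y)Y\|_{L^2X^m}\le C\|Y\|^2$, with the corresponding Lipschitz estimate. So there is a unique solution with $\|Y\|\le\delta_1$ when $|a|<\delta\ll\delta_1$, and it satisfies $\|Y\|\le C|a|$. By the implicit function theorem, it is holomorphic in $(\gamma,a)$, with values in $L^2X^{m+1}\cap H^1X^m$. Real contours give the assertions of Proposition \ref{neck} about real $L$.

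For smooth contours, the endpoint values $Y(\pm\ell)$ depend on $\gamma$ only through $L$. Indeed, they are unchanged by small reparametrizations fixing $0$ and $\pm\ell$. So their derivative in $\gamma$ vanishes on $\psi\gamma'$ for every smooth real function $\psi$ vanishing at these three points. This derivative is complex linear and $\gamma'\ne0$. It therefore vanishes on all smooth variations fixing these points, and we conclude by convexity.

Let $L\in Q(A,1)$ with $A$ large, and take $\ell=\re L$. Use the contour
\[ \gamma_L(u)=u+i(\im L)\,\psi_0(u/\ell), \]
where $\psi_0$ is smooth, odd, and equal to $1$ on $[\frac12,1]$. We have $|\gamma_L'|\le C\ell$ on $[-\frac\ell2,\frac\ell2]$ and $\gamma_L'=1$ elsewhere, so $\gamma_L\in\mathcal G_\ell$. Define the \emph{outgoing data}
\[ S(L)(a)=\big((\Pi_0+\Pi_+)Y(-\ell),\ (\Pi_0+\Pi_-)Y(\ell)\big). \]
For $L$ near $L_0$, we may reparametrize $\gamma_L$ linearly on $[-\ell_0,\ell_0]$, where $\ell_0=\re L_0$, and then replace it by $\gamma_{L_0}+(L-L_0)u/\ell_0$. So $S$ is holomorphic on $Q(A,1)$. It takes values in the space $\mathcal H$ of maps in $H^\infty(B_\delta)$ which vanish at $0$, and it commutes with conjugation. Finally,
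\[ \|S(L)\|\le C\delta e^{-\kappa\re L}+C\delta^2\le\delta . \]

\subsection{Lengthening a neck}
Attach a real interval of length one at each end of a neck. On these two intervals, prescribe the data $a_\pm$ at the outer ends, and the components $b$ corresponding to outgoing data at the inner ends. The estimates above solve this problem for small $(a,b)$. Let $\mathcal C_1(a,b)$ consist of the resulting incoming data at the inner ends, together with $e^{-\kappa}a_0$. Let $\mathcal C_2(a,b)$ be the outgoing data at the outer ends. These maps are holomorphic, and
\[ \mathcal C_1=D_1a+O(|a|^2+|b|^2),\qquad \mathcal C_2=D_2b+O(|a|^2+|b|^2). \]
The operators $D_1$ and $D_2$ are diagonal, with eigenvalues $e^{-d}$, $d\in\kappa\mathbb N$. Moreover $\|D_1\|\le e^{-\kappa}$ and $\|D_2\|\le1$.

Put $\vartheta=e^{-\kappa/2}$. For small $\delta$, we have $|\mathcal C_1(a,b)|\le\vartheta\delta$ whenever $|a|<\delta$ and $|b|\le C\delta$, and also $\partial_b\mathcal C_1=O(\delta)$. Let $S\in\mathcal H$ with $\|S\|\le\delta$. By Cauchy's estimate, $S$ has a universal Lipschitz bound on $B_{\vartheta\delta}$. So the equation $b=S(\mathcal C_1(a,b))$ has a unique solution $b(a,S)$ in that range, and it is holomorphic in $(a,S)$. Define
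\[ \mathcal R(S)(a)=\mathcal C_2(a,b(a,S)). \]
Restricting a solution of length $L+1$ to the inner neck and to the two intervals, and using uniqueness, we get
\[ S(L+1)=\mathcal R(S(L)). \]
In the same way, $T(L+1)$ is a fixed holomorphic function of $S(L)$.

By the Schwarz lemma, $|S-\tilde S|\le\vartheta\|S-\tilde S\|$ on $B_{\vartheta\delta}$. Hence $\mathcal R$ maps the closed ball of radius $\delta$ of $\mathcal H$ into its interior, with Lipschitz constant $\vartheta(1+C\delta)<1$. Let $S_\infty$ be its fixed point and put $x(L)=S(L)-S_\infty$. If $L\in Q(2A,\frac14)$, then $L-j\in Q(A,1)$ for $0\le j\le\frac12\re L$. So there is $\alpha>0$ such that
\begin{equation}\label{start}
x(L)=O(e^{-\alpha\re L})\quad\text{on }Q(2A,\tfrac14).
\end{equation}
By Taylor's formula, it only remains to prove that $x$ is expandable.

\begin{lem}\label{spec}
The resolvent of $K=D\mathcal R(S_\infty)$ is meromorphic on $\mathbb C\setminus\{0\}$, and its poles lie among $e^{-\kappa},e^{-2\kappa},\dots$
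\end{lem}

\begin{proof}
Differentiation gives $(K\dot S)(a)=M(a)\dot S(\varphi(a))$, where $\varphi(a)=\mathcal C_1(a,b(a,S_\infty))$. Here $\varphi(0)=0$, $D\varphi(0)=D_1$, $M(0)=D_2$ and $\|M\|\le2$. So $K$ preserves the complemented subspace $\mathcal H_j$ of maps vanishing to order at least $j$ at $0$. Its norm on $\mathcal H_j$ is at most $2\vartheta^j$.

On $\mathcal H_j/\mathcal H_{j+1}$, which is the space of symmetric $j$-linear maps, $K$ acts by $U\mapsto D_2U(D_1\cdot,\dots,D_1\cdot)$. Given $B$, split the source and the target into finitely many eigenspaces and a remainder on which $D_1$, respectively $D_2$, has norm at most $e^{-B}$. The space of all $j$-linear maps then splits into finitely many invariant pieces. On each piece, the action is either multiplication by some $e^{-d}$ with $d\ge\kappa$, or has norm at most $e^{-B}$.

Now take $j$ with $2\vartheta^j\le e^{-B}$. The operator $K$ is block triangular with respect to $\mathcal H=\mathcal H_1\supset\dots\supset\mathcal H_j$. This proves the assertion outside the disc of radius $e^{-B}$, and $B$ is arbitrary.
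\end{proof}

\subsection{The expansion}
Call a finite sum of terms \eqref{terms} an \emph{exponential polynomial}. Suppose that $x$ is an exponential polynomial up to $O(e^{-B\re L})$ on some quadratic region, with $B\ge\alpha$. By \eqref{start}, this holds for $B=\alpha$. Choose $B'\in(B+\frac\alpha2,B+\alpha)$ with $B'\notin\kappa\mathbb N$. We show that the same holds for $B'$, which completes the proof by induction.

Taylor's formula for $\mathcal R$ and \eqref{start} give
\[ x(L+1)=Kx(L)+f(L)+O(e^{-B'\re L}), \]
where $f$ is an exponential polynomial. The equation $x_1(L+1)=Kx_1(L)+f(L)$ has an exponential polynomial solution. To see this, treat each exponent $d$ separately and use Lemma \ref{spec} to split off the generalized eigenspace of $e^{-d}$. On its complement, $K-e^{-d}$ is invertible and the system for the coefficients is triangular. On the generalized eigenspace, $K-e^{-d}$ is nilpotent, and one sums a polynomial.

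The difference $x_2=x-x_1$ is bounded and satisfies
\[ x_2(L+1)=Kx_2(L)+O(e^{-B'\re L}). \]
Split it as $x_<+x_>$, according to the parts of the spectrum inside and outside the circle of radius $e^{-B'}$. Write $K_<$ and $K_>$ for the restrictions of $K$.

We have $\|K_<^j\|\le Ce^{-B''j}$ for some $B''>B'$. Iterating the equation gives
\[ x_<(L)=K_<^jx_<(L-j)+O(e^{-B'\re L}). \]
Take $j=\lceil(B'/B'')\re L\rceil$. If $L$ lies in a sufficiently small quadratic region, then $L-j$ lies in the previous one. So $x_<(L)=O(e^{-B'\re L})$ there.

By Lemma \ref{spec}, $K_>^L$ is an operator-valued exponential polynomial, with exponents smaller than $B'$. So the limit
\[ c(L)=\lim_{j\to\infty}K_>^{-L-j}x_>(L+j) \]
exists, and $x_>(L)=K_>^Lc(L)+O(e^{-B'\re L})$. The function $c$ is holomorphic and $1$-periodic, so it extends to an entire function. Evaluate it at a translate of $L$ whose real part is comparable to $1+|\im L|^{1/2}$. This gives
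\[ \|c(L)\|\le C\exp\big(C|\im L|^{1/2}\big). \]
All the nonconstant Fourier coefficients of $c$ therefore vanish, and $c$ is constant. Thus
\[ x=x_1+K_>^Lc+O(e^{-B'\re L}), \]
as required. This proves Proposition \ref{neck}. \qed

\end{document}
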